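\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theoremx}{Theorem}
\newtheorem{corollaryx}[theoremx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}
\def\P{{\mathbb P}}\def\bG{{\mathbb G}}
\def\cO{{\mathcal O}}\def\cE{{\mathcal E}}\def\cS{{\mathcal S}}\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}\def\cX{{\mathcal X}}\def\cN{{\mathcal N}}\def\cL{{\mathcal L}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ord}{ord}

\title{A uniform limit to geometry-of-numbers methods\\ for counting fields of degree at least seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
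We prove that for $n\geq7$, every parametrization of $S_n$-extensions by a graded vector space with irreducible discriminant falls short of Bhargava's conjecture by a fixed power of the discriminant. Its exponent is at most $11/12+1/(2n)$, whatever the dimension of the space, while the conjectured exponent is $1$.
\end{abstract}

\section{Introduction}

The densities of discriminants of cubic, quartic and quintic fields were found by parametrizing these fields by points of a vector space, and then counting lattice points \cite{DH,B4,B5}. Bhargava, Shankar and Wang \cite{BSW} carried this out over every global field $F$. They conjectured, following \cite{Bmass}, that for every $n$ the number of degree-$n$ extensions of $F$ with Galois group $S_n$ and discriminant of norm $X$ (or at most $X$, for number fields) grows like an explicit constant times $X$. For $F=\F_q(t)$, with $q$ large and prime to $n!$, a version of this is now a theorem of Landesman and Levy \cite{LL}; see also \cite{Ma}.

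It is natural to ask how much of this count a parametrization can reach when $n$ is large. The prehomogeneous spaces of \cite{WY} stop at $n=5$, but a useful space need not be prehomogeneous. Monic polynomials give $\gg X^{1/2+1/n}$ number fields, and binary forms give $\gg X^{1/2+1/(n-1)}$ \cite{SqI,SqII}. One might hope that larger spaces would give exponents approaching $1$. The purpose of this article is to show that they do not, and that the loss is bounded below by an absolute constant.

Let $V=\C^k$, and give its coordinates positive integer weights $a_1,\dots,a_k$. Let $\Delta$ be an irreducible weighted homogeneous polynomial on $V$ of weighted degree $D$. By an \emph{$S_n$-family with discriminant $\Delta$}, we mean a connected \'etale Galois cover of $V\setminus\{\Delta=0\}$ with group $S_n$, whose inertia along $\Delta=0$ is generated by a transposition. All the parametrizations mentioned above are of this kind. We assume no group action on $V$, no bound on $k$ or $D$, and nothing about the singularities of $\Delta$.

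Let $C$ be a smooth projective curve of genus $g$, and let $L$ be a line bundle of degree $m$ on $C$. The analogue of a box of lattice points is
\[
V(L):=\bigoplus_{j=1}^k H^0(C,L^{a_j}).
\]
Each $x\in V(L)$ with $\Delta(x)\neq0$ gives a degree-$n$ cover of $C$, branched only at the $b:=Dm$ zeros of $\Delta(x)$. Let $r(L)$ denote the dimension of the image of the map $x\mapsto\operatorname{div}\Delta(x)$. Only finitely many covers have a given branch divisor, so $r(L)$ is the number of moduli reached by the family. The space of all covers with $b$ simple branch points has dimension $b$. Thus $r(L)/b$ is the exponent of the family.

Our main theorem is the following.

\begin{theoremx}\label{main}
Let $n\geq7$, and fix an $S_n$-family and a genus $g$. For every complex curve $C$ of genus $g$ and every line bundle $L$ on $C$ of sufficiently large degree, we have
\[
r(L)<\Bigl(\frac{11}{12}+\frac1{2n}\Bigr)b.
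\]
\end{theoremx}

The constant equals $1$ at $n=6$, and is at most $83/84$ for all $n\geq7$. For global function fields we deduce:

\begin{theoremx}\label{count}
Let $n\geq7$, let $\Delta\in\Z[x_1,\dots,x_k]$ be the discriminant of an $S_n$-family, and let $\delta$ be its total degree. Let $\epsilon>0$. Let $F$ be the function field of a curve $C$ over $\F_q$, where $q\geq(\delta\, n!)^{1/\epsilon}$ is prime to $n!$. Consider the degree-$n$ extensions of $F$ that are unramified outside the zeros of some nonzero $\Delta(x)$, with $x\in V(L)$ and $\deg L=m$. Their number is
\[
O_{F,\Delta}\bigl(X^{11/12+1/(2n)+\epsilon}\bigr),\qquad\text{where }X=q^{Dm}.
\]
\end{theoremx}

In the geometry of numbers one uses parametrizations in which each extension arises from few points of the box. We call an $S_n$-family \emph{faithful} if, for $C=\P^1$, the general fiber of the map from $V(L)$ to covers has dimension $o(m)$.

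\begin{corollaryx}\label{faithful}
Every faithful $S_n$-family with $n\geq7$ satisfies
\[
a_1+\dots+a_k\leq\Bigl(\frac{11}{12}+\frac1{2n}\Bigr)D.
\]
Hence, over any number field $F$, the box given by $|x_j|\leq H^{a_j}$ in every embedding contains only $O(X^{11/12+1/(2n)})$ integral points, where $X=H^{D[F:\Q]}$ is the size of the norm of $\Delta$ on the box.
\end{corollaryx}

By contrast, the spaces for $n=3,4,5$ have all weights $1$ and $k=D=4,12,40$.

These results do not prove any new case of the conjecture of \cite{BSW}. They show that counting points in boxes in such spaces cannot do so for $n\geq7$, and cannot even approach the conjectured exponent. They say nothing about $n=6$ or about reducible discriminants. We do not expect $11/12$ to be optimal: we know no families that beat $1/2+O(1/n)$.

\medskip
\noindent\textbf{Methods.} Suppose that $r(L)\geq\theta b$. We let $x$ depend on a parameter $s\in\P^1$, and study the collisions of its branch points. In the style of Harris and Mumford \cite{HM}, we prove two inequalities for the numbers of collisions of each type, and show that they are incompatible.

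The first inequality is the product formula for a product of Jacobian determinants. It bounds collisions of overlapping transpositions in terms of collisions of equal transpositions.

The second goes the other way, and comes from Bogomolov's inequality. That inequality was applied to the Tschirnhausen and syzygy bundles of a cover in \cite{St,BZ,DP}; bundles attached to arbitrary representations of $S_n$ are studied in \cite{CVZ}. It requires semistability. Our covers lie in a subvariety of Hurwitz space whose codimension may be proportional to $b$, and there these bundles can be very unstable.

The main new point is to give the bundles the parabolic weight $2\theta-1$ in place of the usual weight $1$. We prove that they are then semistable up to a bounded error, whatever their rank. This is what makes the result uniform in $n$. The proof is a second fundamental form argument of Grauert--M\"ulich type, related to the work of \cite{BHH,LLi} on general isomonodromic deformations. When $\theta>5/6$, the same bundles are unstable locally at the cusps of the branch curve, and we use this to strengthen Bogomolov's inequality.

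\medskip
The article is arranged as follows. Section 2 fixes notation and records facts about the generic member of a family and about characters of $S_n$. In Section 3 we describe the collisions and prove the first inequality. In Section 4 we prove the semistability result, and in Section 5 we deduce the second inequality. Section 6 contains the proofs of the main theorems.

\section{Preliminaries}

\subsection{Notation}

Fix $n\geq7$, an $S_n$-family, a complex curve $C$ of genus $g$, and a line bundle $L$ of large degree $m$. Let $\delta$ be the total degree of $\Delta$. Implied constants depend only on the family and on $g$. We set
\[
\theta=\frac{11}{12}+\frac1{2n},\qquad w=2\theta-1,\qquad \lambda=\frac{\theta(2-\theta)}2,
\]
so that $5/6<w<1$ and $0.49<\lambda<1/2$. Until the end of the proof of Theorem \ref{main}, we assume for a contradiction that
\begin{equation}\label{hyp}
r(L)\geq\theta b.
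\end{equation}

Let $\omega$ be a nonzero holomorphic $1$-form on $C$ if $g\geq1$, and let $\omega=dt$ if $C=\P^1$. Let $k_0\subset\C$ be a countable algebraically closed field over which all these data are defined. A point of a vector space defined over $k_0$ is \emph{generic} if its coordinates are algebraically independent over $k_0$.

The loop traced by an orbit of $\bG_m$ is central in $\pi_1(V\setminus\{\Delta=0\})$, so it maps to the identity of $S_n$. The cover is therefore $\bG_m$-equivariant. Hence, for a line bundle $M$ on any variety, a section $x$ of $\bigoplus M^{a_j}$ defines an \'etale $S_n$-cover of the locus $\Delta(x)\neq0$.

\subsection{The generic member of a family}\label{secgen}

Let $x\in V(L)$ be generic, and let $K$ be the algebraic closure of $k_0(x)$.

\begin{lemma}\label{gen}
The zeros $u_1,\dots,u_b\in C(K)$ of $\Delta(x)$ are distinct, and $\operatorname{Gal}(K/k_0(x))$ permutes them doubly transitively. The associated $S_n$-cover $\widetilde C\to C$ is geometrically connected.
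\end{lemma}

\begin{proof}
Since $m$ is large, evaluation of $V(L)$ at any two points of $C$ is surjective. The incidence variety $\{(x,u):\Delta(x)(u)=0\}$ is thus reduced, so the zeros are distinct. The variety of triples $(x,u,u')$, with $u\neq u'$ both zeros of $\Delta(x)$, is a locally trivial bundle over $C^2$ minus the diagonal. Its fibers are irreducible because $\Delta$ is. This gives double transitivity.

Locally on $C$, the evaluation map $C\times V(L)\to C\times V$ is a projection with affine spaces as fibers. So the pulled-back cover of $C\times V(L)$ is irreducible. The geometric monodromy group of $\widetilde C$ is therefore normal in $S_n$, and it contains a transposition.
\end{proof}

Write $\Omega_K=\Omega_{K/k_0}$ and $du_i=u_i^*\omega\in\Omega_K$. These forms span a space of dimension $r(L)$. Put $r=\lceil\theta b\rceil$. Let $\cA$ be the set of $r$-element sets $A$ of indices such that the $du_i$, $i\in A$, are linearly independent. By \eqref{hyp} it is nonempty, and it is Galois stable. By Lemma \ref{gen}, a uniformly random $A\in\cA$ satisfies, for $i\neq j$,
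\begin{equation}\label{prob}
\Pr(i\in A)=\frac rb,\qquad \Pr(i,j\in A)=\frac{r(r-1)}{b(b-1)}=\theta^2+O(1/b).
\end{equation}
The mean of $|A\cap J|$ is thus at least $\theta|J|$ for every set $J$ of indices. Therefore
\begin{equation}\label{rank}
\dim\langle du_i:i\in J\rangle\geq\theta|J|.
\end{equation}

\subsection{Characters at pairs of transpositions}

Let $U$ be an irreducible representation of $S_n$, with dimension $d$ and character $\chi$. For a transposition $\tau$, let $\tau^\circ=\tau-\chi(\tau)/d\in\operatorname{End}(U)$. Let $c_0$, $c_1$, $c_2$ denote the value of $\tr(\tau^\circ\tau'^\circ)/d$ when $\tau$ and $\tau'$ are, respectively, equal, overlapping in one letter, and disjoint. The sum of all the $\tau^\circ$ vanishes by Schur's lemma, so
\begin{equation}\label{schur}
c_0+2(n-2)c_1+\tbinom{n-2}2c_2=0.
\end{equation}
Since $c_0-c_1=1-\chi((123))/d$, the restriction of $U$ to $S_3$ contains the two-dimensional irreducible representation $d(c_0-c_1)/3$ times.

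\begin{lemma}\label{chars}
The standard representation $U_-$ has $c_0>0>c_2$. The representation $U_+$ attached to the partition $(\lceil n/2\rceil,\lfloor n/2\rfloor)$ has $c_0>0$ and $c_2>0$.
\end{lemma}

\begin{proof}
For $U_-$ we have $c_0=4(n-2)/(n-1)^2$ and $c_2=-4/(n-1)^2$.

The eigenvalues of the Jucys--Murphy element $\sum_{i<n}(i\,n)$ on $U_+$ are the contents of the removable boxes. They lie in $\{j-2,j\}$, where $j=\lfloor n/2\rfloor$. Their mean is $(n-1)\chi(\tau)/d$. Hence $0\leq\chi(\tau)/d\leq1/2$ and $c_0\geq3/4$. Their variance is $(n-1)(c_0+(n-2)c_1)$, and is at most $1$. So $c_0+(n-2)c_1\leq1/6<c_0/2$, and \eqref{schur} gives $c_2>0$.
\end{proof}

\section{Collisions of branch points}

Let $\cX=\bigoplus_jH^0\bigl(C\times\P^1,(L\boxtimes\cO(m))^{a_j}\bigr)$, and let $x\in\cX$ be generic. Write $s$ for the coordinate on $\P^1$, and call the curves $C\times\{s\}$ \emph{fibers}. The restriction of $x$ to a very general fiber is a generic point of $V(L)$.

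We obtain a normal surface $\widetilde P$, Galois over $C\times\P^1$ with group $S_n$, and branched only along the curve $B=\{\Delta(x)=0\}$. This curve has degree $b$ on the fibers and on the curves $\{u\}\times\P^1$. We call a point of $B$ \emph{special} if the fiber through it meets $B$ there with multiplicity $\mu\geq2$.

\subsection{Special points and clusters}

\begin{lemma}\label{jets}
Each fiber contains at most one special point, and no special point lies over a pole of $\omega$. At a special point, either $B$ is smooth and $\mu=2$, or $B$ is singular of multiplicity exactly $\mu$. In both cases $\mu\leq\delta$.
\end{lemma}

\begin{proof}
The space $\cX$ surjects onto the $2$-jets at any two points. Let $t$ be a local coordinate on $C$. A point is special when $\Delta(x)=d\Delta_x(\partial_tx)=0$, a condition of codimension $2$ on jets. Pairs of points on a common fiber form a threefold, and the points over a pole of $\omega$ form a curve. This gives the first sentence.

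Each of the following further conditions raises the codimension to at least $3$, and so never occurs:
\begin{itemize}
\item $x$ is a smooth point of $\{\Delta=0\}$, and $\partial_s\Delta(x)=0$ or $\partial_t^2\Delta(x)=0$;
\item $x$ is a singular point of $\{\Delta=0\}$, and $\partial_tx$ lies in the tangent cone there.
\end{itemize}
If $x$ is a singular point, it follows that $\mu$ is the multiplicity of $\Delta$ at $x$. The multiplicity of $B$ lies between these two numbers.
\end{proof}

Take coordinates $(t,s)$ centered at a special point. There $B$ is given by $\mu$ Puiseux series $t=u_i(s)$. Let $\nu$ be the order of vanishing in $s$. For $\rho>0$, the relation $\nu(u_i-u_j)\geq\rho$ is an equivalence relation. A \emph{cluster} $e$ is a set of at least two indices that is an equivalence class for some $\rho>0$. Its \emph{length} $\ell_e$ is the length of the interval of such $\rho$. Thus $\nu(u_i-u_j)=\sum_{e\ni i,j}\ell_e$. By Lemma \ref{jets}, at a singular point the cluster of all $\mu$ indices has length at least $1$.

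After a base change, $B$ splits into $b$ sections. Dividing intersection numbers by the degree of the base change, their self-intersections add up to $(2-2g)b$, while $B^2=2b^2$. Hence, summing over the clusters at all special points,
\begin{equation}\label{total}
\sum_e\ell_e\,|e|(|e|-1)=2b(b+g-1).
\end{equation}

For small $s\neq0$, the points of a cluster $e$ are the branch points in a small disc in the fiber. The monodromy group $G_e$ of the cover over this disc is generated by transpositions $\tau_i$, $i\in e$. No fiber lies in the branch locus. So the braid described by $u_1,\dots,u_\mu$ as $s$ circles $0$ fixes $(\tau_1,\dots,\tau_\mu)$. When $\mu=2$, this braid consists of $2\ell_e$ half twists. Therefore $\ell_e\in\Z$ if $\tau_1,\tau_2$ are disjoint, and $\ell_e\in\frac32\Z$ if they overlap.

We name three kinds of special points with $\mu=2$:
\begin{center}
\begin{tabular}{|c|c|c|}\hline
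Name & $\ell_e$ & $\tau_1,\tau_2$\\\hline
tangency & $1/2$ & equal\\
node & $1$ & disjoint\\
cusp & $3/2$ & overlapping\\\hline
\end{tabular}
\end{center}
We denote their numbers by $N_{\rm t}$, $N_{\rm n}$ and $N_{\rm c}$. All other special points are called \emph{deep}. They are singular points of $B$.

\subsection{The product formula}

\begin{proposition}\label{first}
We have
\[
-\lambda N_{\rm t}+\frac{\theta^2}2N_{\rm c}+\sum_{\rm deep}\Bigl(\sum_e\ell_e(\theta|e|-1)-1\Bigr)\leq O(b),
\]
where the inner sum is over the clusters at the given deep point.
\end{proposition}

\begin{proof}
View $u_1,\dots,u_b$ as algebraic functions on $\cX\times\P^1$ with values in $C$. Let $\xi_1,\dots,\xi_r$ be general constant vector fields on $\cX$, defined over $k_0$. Restriction from $\cX$ to a fiber is surjective, so the determinants
\[
\Phi_A=\det\bigl(\omega(\xi_\alpha u_i)\bigr)_{i\in A,\ 1\leq\alpha\leq r}\qquad(A\in\cA)
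\]
are nonzero. The product $\prod_A\Phi_A^2$ is Galois invariant, and so restricts to a nonzero rational function on $\{x\}\times\P^1$. Hence the mean over $A$ of the order of $\Phi_A$, summed over all points of $\P^1$, is zero. We bound each local term from below.

If $u_i$ is not at a special point, its row is holomorphic except where $u_i$ meets a pole of $\omega$. These poles contribute at least $-2b$ in total.

Now consider a special point. As $x$ is generic, the point persists when $x$ varies slightly, on a fiber $s=s_0(x)$ and with the same clusters and lengths. Put $z=s-s_0(x)$, and let $H$ be a local primitive of $\omega$. The rows in question are $\xi_\alpha H(u_i)$, and $H(u_i)$ is a Puiseux series in $z$ whose coefficients are holomorphic in $x$.

At a node, these rows are holomorphic. At a tangency or a cusp, we have $H(u_i)=f_0\pm z^{\ell_e}f_1$ with $f_0,f_1$ holomorphic. Then $\nu(\Phi_A)\geq\ell_e-1$ if $A$ contains both indices, and $\nu(\Phi_A)\geq\min(0,\ell_e-1)$ if it contains one. By \eqref{prob}, the mean is at least $-\lambda+O(1/b)$ at a tangency and $\theta^2/2+O(1/b)$ at a cusp. The errors add up to $O(b)$ by \eqref{total}.

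At a deep point, call a column $(y_i)$ \emph{regular} if $\nu(y_i)\geq0$ and $\nu(y_i-y_j)\geq\nu(u_i-u_j)$ for all $i,j$. Subtracting rows within each cluster, starting from the smallest clusters, shows that a determinant with regular columns and row set $A$ has order at least $\sum_e\ell_e\max(|A\cap e|-1,0)$. We have
\[
\xi_\alpha H(u_i)=\xi'_\alpha H(u_i)-\frac{\xi_\alpha(s_0)}z\cdot z\partial_zH(u_i),
\]
where $\xi_\alpha'$ differentiates only the coefficients of the Puiseux series. The columns $\xi'_\alpha H(u_i)$ and $z\partial_zH(u_i)$ are regular. The second does not depend on $\alpha$, so it occurs at most once in each nonzero term of the expansion of $\Phi_A$ by columns. Thus $\nu(\Phi_A)\geq\sum_e\ell_e(|A\cap e|-1)-1$. Taking the mean completes the proof.
\end{proof}

\section{Semistability of the parabolic resolvent bundles}

In this section $x\in V(L)$ is generic, and we work over the field $K$ of \S\ref{secgen}. Let $Y\to\widetilde C$ be a finite map of smooth connected curves, on which $w$ times the ramification divisor of $\widetilde C\to C$ becomes integral. Degrees on $Y$ are divided by $\deg(Y/C)$. At a ramification point of $\widetilde C$, we write $\tau$ for the generator of inertia and $z$ for a uniformizer. We write $z^w$ for a local function on $Y$ with $w$ times the order of $z$.

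For an irreducible representation $U$ of $S_n$, define the vector bundle
\[
\cE_U=\{v\in U\otimes\cO_Y:\ (1-\tau)v\equiv0\bmod z^w\ \text{above every ramification point}\}.
\]

\begin{theorem}\label{ss}
Under the assumption \eqref{hyp}, consecutive Harder--Narasimhan slopes of $\cE_U$ differ by at most $3g+1$.
\end{theorem}

Harder--Narasimhan filtrations commute with finite pullback in characteristic $0$, so we may assume that $Y$ is Galois over $C$. We use differentials over $k_0$, which include the directions in which $x$ varies. Thus
\[
\Omega:=\Omega_{C_K/k_0}=K_C\oplus(\cO_C\otimes\Omega_K).
\]
Let $\Omega(\log)$ denote the sheaf of such forms with logarithmic poles at $u_1,\dots,u_b$. Near a ramification point, its pullback to $Y$ is generated by $dz/z$ and $\Omega_K$. Let $\Omega_w$ be the subsheaf of this pullback that is generated there by $z^{-w}dz$ and $\Omega_K$, and is unchanged elsewhere.

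\begin{lemma}\label{cot}
Every subbundle of $\Omega_w$ has slope at most $3g+1$.
\end{lemma}

\begin{proof}
The maximal destabilizing subbundle is Galois invariant. So it agrees generically with the pullback of a subbundle $\cG\subset\Omega(\log)$. Let $J$ be the set of $i$ such that the residue at $u_i$ is nonzero on $\cG$. The degree of the subbundle of $\Omega_w$ is then
\begin{equation}\label{degG}
\deg\cG-\frac{1-w}2|J|=\deg\cG-(1-\theta)|J|.
\end{equation}

Fix $u_0\in C(k_0)$, and let $\cN=K_C(-4g\,u_0)$. Both $\cN$ and $K_C\otimes\cN$ have negative degree, so $H^0(\Omega\otimes\cN)=0$. A section of $\cG\otimes\cN$ is therefore determined by its residues $\gamma_i\,\omega(u_i)$, where $i\in J$ and $\gamma_i\in K$. Its $\Omega_K$-component is a meromorphic $1$-form on $C$ with values in $\Omega_K$. This form has residue $-\gamma_i\,du_i$ at $u_i$ and no other poles. The residue theorem gives $\sum_{i\in J}\gamma_i\,du_i=0$. By Riemann--Roch and \eqref{rank},
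\[
\deg\cG-(3g+1)\rk\cG\leq h^0(\cG\otimes\cN)\leq(1-\theta)|J|.
\]
Comparing with \eqref{degG} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Let $\cS'$ be a nonzero proper step of the filtration. By uniqueness, it agrees generically with the pullback of an $S_n$-equivariant subbundle $\cS\subset U\otimes\cO_{\widetilde C}$. Differentiation gives the $\cO_{\widetilde C}$-linear map
\[
\cS\longrightarrow(U\otimes\cO_{\widetilde C}/\cS)\otimes\Omega_{\widetilde C/k_0}.
\]
This map is nonzero. Otherwise $\cS$ would be constant on the connected curve $\widetilde C$, and so would be a subrepresentation of $U\otimes K$.

We claim that its pullback to $Y$ sends $\cS'$ into $(\cE_U/\cS')\otimes\Omega_w$. At a ramification point, choose a local basis $\{v_j\}\cup\{v'_j\}$ of $\cS$ such that the $v_j$ reduce to a basis for the kernel of $1-\tau$ on the fiber of $\cS$. As $w\leq1$, the $v_j$ and the $z^wv_j'$ form a local basis of $\cS'$. Since $(1-\tau)v_j$ is divisible by $z$, the coordinates of $(1-\tau)\,dv_j$ lie in $\langle dz,z\Omega_K\rangle\subset z^w\Omega_w$. Hence $dv_j\in\cE_U\otimes\Omega_w$. It is clear that $z^wdv_j'\in\cE_U\otimes\Omega_w$. This proves the claim.

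Tensor products of semistable bundles are semistable in characteristic $0$. So the existence of this nonzero map gives
\[
\mu_{\min}(\cS')\leq\mu_{\max}(\cE_U/\cS')+\mu_{\max}(\Omega_w),
\]
and the theorem follows from Lemma \ref{cot}.
\end{proof}

\section{Computing the Chern classes}

We return to the surface $\widetilde P$ of Section 3, and fix an irreducible representation $U$ of dimension $d$. For a cluster $e$, put
\[
T_e=\frac1{|G_e|}\sum_{h\in G_e}\sum_{i\in e}h\tau_i^\circ h^{-1},\qquad Q_e=\frac{\tr(T_e^2)}d\geq0.
\]
The number $Q_e$ is a linear form in $(c_0,c_1,c_2)$ whose coefficients do not depend on $U$. In this section we prove:

\begin{proposition}\label{second}
Summing over the clusters at all special points, we have
\[
\sum_e\ell_e(Q_e-c_0|e|)+4(c_0-c_1)\Bigl(1-\frac2{3w}\Bigr)^2N_{\rm c}\leq O(b).
\]
\end{proposition}

For a torsion-free sheaf $\cE$ on a smooth projective surface, write
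\[
\Theta(\cE)=\ch_2(\cE)-\frac{\ch_1(\cE)^2}{2\rk\cE}.
\]
We extend $\cE_U$ to a bundle on a surface and compute $\Theta$. We then bound $\Theta$ from above using Theorem \ref{ss}. Intersection numbers on a surface generically finite over $C\times\P^1$ are divided by its degree, unless we say otherwise.

\subsection{Extending the bundle}

Make a base change of $\P^1$ over which $B$ splits into sections. Blow up points where two sections meet until their strict transforms $\sigma_1,\dots,\sigma_b$ are disjoint. For each center $p$, let $E_p$ be the total transform of the exceptional curve, and let $e(p)$ be the cluster of sections through $p$. The $E_p$ are mutually orthogonal. We have $\sigma_i\cdot E_p=-E_p^2$ for $i\in e(p)$, and $\sigma_i$ is disjoint from $E_p$ otherwise. Moreover,
\begin{equation}\label{int}
\sum_{e(p)=e}E_p^2=-\ell_e,\qquad\sum_i\sigma_i^2=(2-2g)b-\sum_e\ell_e|e|.
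\end{equation}

Choose a smooth projective surface $\Sigma$, generically finite over $C\times\P^1$, that dominates both this surface and the blow-up of $\widetilde P$ at the points above the cusps. By resolution and Kawamata's covering lemma \cite[\S4.1]{Laz}, we may assume that the pullbacks of the $\sigma_i$ and $E_p$ are supported on a simple normal crossings divisor. We may also assume that their multiplicities are divisible enough to make all the divisors below integral.

We attach to each $\sigma_i$ and each $E_p$ a locally constant function with values in $\operatorname{End}(U)$, defined near its preimage in $\Sigma$. For $\sigma_i$, we take $A_i=(1-\tau)/2$, where $\tau$ generates inertia. A small polydisc around $p$ meets each nearby fiber in a disc that contains exactly the branch points of $e=e(p)$. On each component of the cover of that disc, we take
\[
A_p=\frac1{|G_e|}\sum_{h\in G_e}\sum_{i\in e}h\,\frac{1-\tau_i}2\,h^{-1},
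\]
where $G_e$ is the stabilizer of the component. This does not depend on the choice of loops, so it is locally constant off the special fiber. It extends across that fiber because $\Sigma$ is smooth, and so does $A_i$.

These operators are semisimple with rational eigenvalues, and $A_p$ is central in $\Q[G_e]$. If the supports of two of our divisors meet, their sets of indices are nested. So the two operators commute there. The trace of their product is constant on the overlap.

For each component $\Gamma$ of the normal crossings divisor, put
\[
A_\Gamma=\frac w2\Bigl(\sum_i\ord_\Gamma(\sigma_i)A_i+\sum_p\ord_\Gamma(E_p)A_p\Bigr).
\]
Near any point of $\Sigma$, decompose $U$ into joint eigenspaces of the $A_\Gamma$ for the components through the point. Twist the eigenspace with eigenvalues $(\alpha_\Gamma)$ by $\cO(-\sum\alpha_\Gamma\Gamma)$. This defines a vector bundle $\cE$ on $\Sigma$. Its restriction to a component of a very general fiber is $\cE_U$.

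The trivial connection has logarithmic poles on $\cE$, with residues $A_\Gamma$. The formula for Chern classes in terms of residues \cite[Appendix B]{EV} gives
\[
\ch_1(\cE)=-\sum_\Gamma\tr(A_\Gamma)\Gamma,\qquad \ch_2(\cE)=\frac12\sum_{\Gamma,\Gamma'}\tr(A_\Gamma A_{\Gamma'})\,\Gamma\cdot\Gamma'.
\]
So $\Theta(\cE)$ is given by the second sum with each operator replaced by its traceless part. The traceless parts of $A_i$ and $A_p$ are $-\tau_i^\circ/2$ and $-T_{e(p)}/2$. Also $\sum_{i\in e}\tr(T_e\tau_i^\circ)=\tr(T_e^2)$. Expanding and using \eqref{int}, we obtain
\begin{equation}\label{theta}
\Theta(\cE)=\frac{dw^2}{32}\Bigl(c_0\sum_i\sigma_i^2+2\sum_e\ell_eQ_e-\sum_e\ell_eQ_e\Bigr)
=\frac{dw^2}{32}\sum_e\ell_e(Q_e-c_0|e|)+O(b).
\end{equation}

\subsection{Modifying the bundle at the cusps}

Above a cusp, $\widetilde P$ has $n!/6$ points. Near each of them, the cover is the quotient map $W\to W/S_3$, where $W$ is the two-dimensional reflection representation. Let $\Gamma$ be the exceptional curve in the blow-up of $0\in W$, and let $M$ be the sum of the strict transforms of the three mirrors. We first compute on this blow-up, without normalizing, so that $\Gamma^2=-1$ and $M\cdot\Gamma=3$.

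In suitable coordinates $B$ is $t^2=s^3$, where $s$ and $t$ are the basic invariants of degrees $2$ and $3$. The sum of the $E_p$ above the cusp is the divisor of the ideal $(t,s^{3/2})$, which is $3\Gamma$. Each of these $A_p$ acts as the identity on every copy of $W$ in $U$. Such a copy therefore gives a local direct summand $\cE_W$ of $\cE$. Its determinant is $\cO(-wM-3w\Gamma)$, which has degree $0$ on $\Gamma$.

Along each mirror, the tautological subbundle $\cO(\Gamma)\subset W\otimes\cO$ is fixed by the corresponding reflection. As $w\leq1$, it gives a line subbundle $\cL=\cO((1-3w/2)\Gamma)$ of $\cE_W$. Its degree on $\Gamma$ is
\[
\kappa:=\frac{3w}2-1>0.
\]
We replace $\cE_W$ by $\cE_W'=\cL(\kappa\Gamma)+\cE_W(-\kappa\Gamma)$. Both bundles contain $\cE_W(-\kappa\Gamma)$. The quotients are $\cE_W|_{\kappa\Gamma}$ and $\cL(\kappa\Gamma)|_{2\kappa\Gamma}$, respectively. They have the same $\ch_1$, and their $\ch_2$ are $\kappa^2$ and $2\kappa^2$. So the replacement raises $\Theta$ by $\kappa^2$.

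Let $\cE'$ be the result of doing this for all $d(c_0-c_1)/3$ copies of $W$, at all points above all cusps. With our normalization,
\begin{equation}\label{gain}
\Theta(\cE')-\Theta(\cE)=\frac{d(c_0-c_1)\kappa^2}{18}N_{\rm c}=\frac{dw^2}{32}\cdot4(c_0-c_1)\Bigl(1-\frac2{3w}\Bigr)^2N_{\rm c}.
\end{equation}

\subsection{Bogomolov's inequality}

We use Bogomolov's theorem in the following form \cite[Theorem 7.3.3]{HL}. If a torsion-free sheaf $\cG$ has $\Theta(\cG)>0$, then it has a saturated subsheaf $\cG'$ such that $\ch_1(\cG')/\rk\cG'-\ch_1(\cG)/\rk\cG$ has positive square and positive degree against ample classes. By the Hodge index theorem, such a class has positive degree against every nonzero nef class. Hence $\Theta(\cG)\leq0$ whenever $\cG$ is semistable on the generic fiber of a fibration.

\begin{proof}[Proof of Proposition \ref{second}]
Let $f$ and $h$ be the pullbacks to $\Sigma$ of a general fiber and of a general curve $\{u\}\times\P^1$. They are nef, with $f^2=h^2=0$ and $f\cdot h=1$. The Hodge index theorem gives $\eta^2\leq2(\eta\cdot f)(\eta\cdot h)$ for every divisor class $\eta$.

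Take the Stein factorization of $\Sigma\to\P^1$. Extend the Harder--Narasimhan filtration of $\cE'$ on its generic fiber to saturated subsheaves $\cE_1\subset\dots\subset\cE_l=\cE'$. Let the graded pieces $\cG_j$ have ranks $d_j$ and slopes $\mu_1>\dots>\mu_l$. Put $\eta_j=\ch_1(\cG_j)/d_j-\ch_1(\cE')/d$. Since $\Theta(\cG_j)\leq0$, partial summation gives
\[
\Theta(\cE')\leq\frac12\sum_jd_j\eta_j^2\leq\sum_jd_j(\eta_j\cdot f)(\eta_j\cdot h)
=\sum_{j<l}(\mu_j-\mu_{j+1})\Bigl(\ch_1(\cE_j)-\frac{\rk\cE_j}d\ch_1(\cE')\Bigr)\cdot h.
\]
The curve $h$ avoids the preimages of the special points. On it, $\cE'$ is a subsheaf of a trivial bundle and has degree at least $-db/2$. In particular $\ch_1(\cE_j)\cdot h\leq0$. By Theorem \ref{ss}, we conclude that $\Theta(\cE')\leq(3g+1)d^2b/2$. The proposition now follows from \eqref{theta} and \eqref{gain}.
\end{proof}

\section{Proof of the main theorems}

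\subsection{The local contributions}

The inequality of Proposition \ref{second} is linear in $(c_0,c_1,c_2)$. By Lemma \ref{chars} and \eqref{schur}, a positive combination of the inequalities for $U_+$ and $U_-$ has
\[
c_0=1,\qquad c_1=-\frac1{2(n-2)},\qquad c_2=0.
\]
In this subsection, $Q_e$ is computed with these values. It is still nonnegative.

The group $G_e$ is a product of symmetric groups on disjoint sets of letters. A factor $S_v$ that contains $j$ of the $\tau_i$ has $v\leq j+1$, and contributes
\begin{equation}\label{Q}
\frac{j^2(n-v)}{(n-2)\binom v2}\ \geq\ q_j:=\frac{2j(n-j-1)}{(j+1)(n-2)}
\end{equation}
to $Q_e$. There are no cross terms, as $c_2=0$. We have $9/10\leq q_j$ for $j\leq3$, and $q_j<8/5$ for $j\leq4$. It follows that $Q_e\geq q_{|e|}$ whenever $|e|\leq4$.

We add $\lambda$ times the combined inequality to that of Proposition \ref{first}. The result says that a sum of local contributions, one from each special point, is at most $O(b)$.

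\begin{lemma}\label{local}
Tangencies and nodes contribute $0$. Each cusp contributes a positive constant depending only on $n$. Each deep point contributes at least $\frac1{32}\sum_e\ell_e$, the sum being over its clusters.
\end{lemma}

\begin{proof}
At a tangency $Q_e=4$, and the contribution is $-\lambda+\lambda=0$. At a node $Q_e=2$, and the contribution is again $0$.

At a cusp $Q_e=q_2$, and $1-2/(3w)=(n+6)/(5n+6)$. The contribution is $\theta^2/2-\lambda\rho$, where
\[
\rho=\frac n{n-2}-\frac{2(2n-3)}{n-2}\Bigl(\frac{n+6}{5n+6}\Bigr)^2=1-\frac{4(n-6)(n^2+4n+12)}{(n-2)(5n+6)^2}.
\]
It is positive exactly when $\rho<\theta/(2-\theta)=1-2(n-6)/(13n-6)$. This holds because $n>6$ and
\[
2(13n-6)(n^2+4n+12)-(n-2)(5n+6)^2=n^3+82n^2+348n-72>0.
\]

A deep point contributes $\sum_e\ell_ey_e-1$, where $y_e=\theta|e|-1+\lambda(Q_e-|e|)$. Using $\lambda<1/2$, together with \eqref{Q} for $|e|\leq4$ and $Q_e\geq0$ otherwise, we find
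\[
y_e\geq
\begin{cases}
\frac12+\frac1n-\frac2{3(n-2)}\geq\frac12 & \text{if }|e|=2,\\[.04in]
1-\frac3{n(n-2)}\geq\frac{32}{35} & \text{if }|e|=3,\\[.04in]
\frac{22}{15}+\frac2n-\frac{12}{5(n-2)}\geq\frac54 & \text{if }|e|=4,\\[.04in]
\frac5{12}|e|-1\geq\frac{13}{12} & \text{if }|e|\geq5.
\end{cases}
\]
It suffices to show that $\sum\ell_ey_e\geq16/15$, for then $\sum\ell_ey_e-1\geq\frac1{16}\sum\ell_ey_e\geq\frac1{32}\sum\ell_e$. Let $e$ now be the cluster of all $\mu$ indices, so that $\ell_e\geq1$. This settles the case $\mu\geq4$.

Suppose $\mu=2$. If $\tau_1=\tau_2$, then $y_e=2\theta-1+2\lambda>1.8$. If they are disjoint, then $\ell_e\geq2$ and $y_e=2\theta-1>5/6$. If they overlap, then $\ell_e\geq3$ and $y_e\geq1/2$.

Suppose $\mu=3$. The numbers $\nu(u_i-u_j)$ have denominator at most $3$. If $\ell_e>1$, then $\ell_ey_e\geq\frac43\cdot\frac{32}{35}$. If $\ell_e=1$ and there is a smaller cluster, then its length is at least $1/3$, and the sum is at least $\frac{32}{35}+\frac16>\frac{16}{15}$.

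Otherwise we have an ordinary triple point. Its braid is the full twist, so $\tau_1\tau_2\tau_3$ is central in $G_e$. In a factor $S_v$ with $v\geq3$, the two or three generating transpositions would then have product $1$, which is impossible. So all factors are $S_2$. Then $Q_e\geq3$ and $y_e\geq3\theta-1>7/4$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{local}, the clusters at the cusps and deep points have total length $O(b)$. Now apply Proposition \ref{second} to $U_+$ alone. Since $Q_e\geq0$ and $|e|\leq\delta$, those points contribute at least $-O(b)$. We obtain
\[
c_0N_{\rm t}+2c_2N_{\rm n}\leq O(b),
\]
where $c_0$ and $c_2$ are positive by Lemma \ref{chars}. So the total length of all clusters is $O(b)$. For large $m$ this contradicts \eqref{total}. Hence \eqref{hyp} is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
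There are $O_F(1)$ line bundles of each degree, so we may fix $L$ and assume that $m$ is large. Lift $C$ and $L$ to the ring of Witt vectors of $\F_q$, and embed this ring in $\C$. The spaces $V(L)$ and $H^0(C,L^D)$ lift to free modules. Let $Z$ be the closure of the image of the lifted map $x\mapsto\Delta(x)$.

By Theorem \ref{main}, the generic fiber of $Z$ has dimension $e\leq\theta b+1$. By B\'ezout's theorem, its degree is at most $\delta^e$. By flatness, the same bounds hold for the special fiber, which contains every value $\Delta(x)$ over $\F_q$. So there are at most $(\delta q)^{\theta b+1}$ such values.

Remove from $C$ the zeros of one nonzero value. The tame fundamental group of the resulting curve over $\F_q$ is topologically generated by $2g+b+1$ elements. As $q$ is prime to $n!$, all extensions of degree $n$ are separable and tame. So the value accounts for at most $(n!)^{2g+b+1}$ extensions. The total is $O\bigl((\delta\,n!)^bq^{\theta b}\bigr)=O(X^{\theta+\epsilon})$.
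\end{proof}

\begin{proof}[Proof of Corollary \ref{faithful}]
For $C=\P^1$ we have $\dim V(L)=m\sum a_j+k$. So a faithful family has $r(L)=m\sum a_j+o(m)$, and the inequality follows from Theorem \ref{main}. The box contains $O\bigl(H^{[F:\Q]\sum a_j}\bigr)$ integral points, which gives the last assertion.
\end{proof}

\end{document}
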